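\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{cor}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Central limit theorem for internal DLA]{Central limit theorem for internal DLA driven by arbitrary Markov chains}
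\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider internal diffusion limited aggregation driven by a Markov chain on a countable set. We show that a bounded linear statistic of the cluster of $n$ particles, centred at its mean and divided by $\sqrt n$, is nearly Gaussian under a single condition: for some $\sqrt n\ll\ell\ll n$, the test function changes little along the chain between its exit from the cluster and its exit from the cluster with $\ell$ more particles. The error bound has absolute constants, and the threshold $\sqrt n$ is sharp. No reversibility, symmetry or shape theorem is needed. If the chain satisfies an invariance principle and the cluster a shape theorem, both without any rate, we identify the limit as white noise swept to the boundary of the limit shape. This gives the scaling limit of the quenched fluctuations on supercritical percolation clusters and on mated-CRT maps. The latter answers the quenched form of a question of Bou-Rabee and Gwynne.
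\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and main results (Theorems~\ref{T:1}--\ref{T:3})}

More than thirty years have passed since \cite{LBG92} determined the shape of internal diffusion limited aggregation (IDLA) on $\Z^d$. In this model particles leave the origin one after another, and each walks until it finds a vacant site and settles there. The cluster of $n$ particles is close to a Euclidean ball. Jerison, Levine and Sheffield \cite{JLS14a} later found that its averaged fluctuations are of order $\sqrt n$ and converge to a variant of the Gaussian free field. Shape theorems are by now available on many graphs. Gaussian limits, on the other hand, have to our knowledge been obtained only on lattices \cite{JLS14a,Dar23} and on cylinders over vertex-transitive graphs \cite{JLS14b,BSY26}. These proofs use explicit harmonic functions or quantitative bounds on the shape. On random planar maps, Bou-Rabee and Gwynne proved a shape theorem for the mated-CRT map and asked whether the fluctuations have a scaling limit \cite[Problem~3]{BG24}.

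The aim of this paper is to show that Gaussian fluctuations come from the growth rule itself and need almost nothing from the underlying space. We first fix the model and the one quantity that enters the error bound.

\begin{definition}[Internal DLA]
Let $X=(X_s)_{s\in\N_0}$ be a Markov chain on a countable set $V$ which, from every starting point, leaves every finite set almost surely. Let $\sigma$ be a probability measure on $V$, the \emph{source}.
\begin{enumerate}
\item For finite $A\subseteq V$ and bounded $f\colon V\to\R$ put
\[
\tau_A:=\min\{s\ge0: X_s\notin A\},\qquad H_Af(x):=\E^x[f(X_{\tau_A})],
\]
and $f(A):=\sum_{x\in A}f(x)$. We write $\|f\|$ for the supremum norm.
\item \emph{Internal DLA} is the process with $A_0=\emptyset$ and $A_{k+1}=A_k\cup\{Z_{k+1}\}$, where $Z_{k+1}$ is the position at time $\tau_{A_k}$ of a new, independent copy of $X$ with initial law $\sigma$.
\end{enumerate}
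\end{definition}

\begin{definition}[Probe and modulus]
A \emph{probe} is a further copy $X$ of the chain, with initial law $\sigma$ and independent of $(A_k)_{k\ge0}$. Write $\tau_k:=\tau_{A_k}$ for its exit times. For $m,\ell\in\N$ put
\[
O_m(f,\ell):=\max_{\tau_{m-1}\le s\le\tau_{m-1+\ell}}\bigl|f(X_s)-f(X_{\tau_{m-1}})\bigr|,\qquad
\omega_m(f,\ell):=\E[O_m(f,\ell)].
\]
\end{definition}

Throughout, $\cN$ is a standard normal variable. Our first result holds for every chain and every source.

\begin{theorem}[Normal approximation]\label{T:1}
Let $n,\ell\in\N$, and let $f_1,\dots,f_n\colon V\to\R$ satisfy $\sum_m\|f_m\|\le1$. Put
\begin{equation}\label{e:F}
F:=\sum_{m=1}^nf_m(A_m),\qquad \Gamma:=\frac{\Var F}{n},\qquad \omega:=\sum_{m=1}^n\omega_m(f_m,\ell).
\end{equation}
Then $\Gamma\le1$, and for every $\varphi\in C^3(\R)$ with bounded second and third derivatives,
\begin{equation}\label{e:main}
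\Bigl|\E\varphi\Bigl(\frac{F-\E F}{\sqrt n}\Bigr)-\E\varphi(\sqrt\Gamma\,\cN)\Bigr|
\le\Bigl(4\omega+\frac{9\sqrt n}{\ell}+\frac{2\ell}{n}\Bigr)\|\varphi''\|+\frac{\|\varphi'''\|}{\sqrt n}.
\end{equation}
\end{theorem}

The basic case is $F=f(A_n)$. The general form also covers joint laws at several times and averages over time.

\begin{remark}[The condition on the modulus]
The bound is small if $\omega$ is small for some $\sqrt n\ll\ell\ll n$. Smallness for all $\ell=o(\sqrt n)$ does not suffice, even on $\Z$ (Subsection~\ref{S:Z}). For most times the condition can be checked without knowing the shape of the cluster (Subsection~\ref{S:noshape}).
\end{remark}

To identify the covariance we let the chains converge. Let $(E,d)$ be a metric space in which closed bounded sets are compact. For each $n$ consider IDLA $(A^n_k)_{k\ge0}$ driven by a chain $X^n$ on $V_n\subseteq E$ with source $\sigma_n$. Fix $a_n\to\infty$ and put $\nu_n:=a_n^{-1}\sum_{x\in V_n}\delta_x$. Let $(X^\infty,(\P^x)_{x\in E})$ be a process on $E$ with continuous paths. For $\Lambda\subseteq E$ we write $\tau_\Lambda:=\inf\{u\ge0:X^\infty_u\notin\Lambda\}$ and $H_\Lambda f(x):=\E^x[f(X^\infty_{\tau_\Lambda})]$.

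\begin{definition}[Notions of convergence; stable sets]\label{D:conv}\leavevmode
\begin{enumerate}
\item Paths $w_n\colon\N_0\to E$ \emph{converge modulo time change} to a continuous path $w$ if for every $T>0$ there are continuous non-decreasing maps $\lambda_n\colon[0,T]\to[0,\infty)$ with $\lambda_n(0)=0$ and
\[
\sup_{u\le T}d\bigl(w_n(\lfloor\lambda_n(u)\rfloor),w(u)\bigr)\to0.
\]
\item Functions $f_n\colon V_n\to\R$ \emph{converge to $f\in C_b(E)$ near $\Lambda$} if $\sup_n\|f_n\|<\infty$ and $\sup_{V_n\cap U}|f_n-f|\to0$ for some open $U\supseteq\overline\Lambda$.
\item A bounded open set $\Lambda$ is \emph{stable} if $\P^x\{\tau_\Lambda=\tau_{\overline\Lambda}<\infty\}=1$ for all $x\in\Lambda$, and $H_\Lambda f$ is continuous on $\Lambda$ for all $f\in C_b(E)$.
\end{enumerate}
\end{definition}

\begin{theorem}[The limit field]\label{T:2}
Let $\mathcal T\subseteq(0,\infty)$, and suppose the following.
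\begin{itemize}
\item[(A1)] $\nu_n$ converges vaguely to a Radon measure $\nu$, and $\sigma_n$ converges weakly to a probability measure $\sigma$.
\item[(A2)] There are $V_n'\subseteq V_n$, with $\sigma_n(V_n')\to1$ and $\nu_n(K\setminus V_n')\to0$ for all compact $K$, which have this property: if $x_n\in V_n'$ and $x_n\to x$ along a subsequence, then the chains $X^n$ started at $x_n$ can be coupled so that, along this subsequence, they converge almost surely modulo time change to $X^\infty$ started at $x$.
\item[(A3)] There are stable sets $\Lambda_t$, $t\in\mathcal T$, increasing in $t$, with $\nu(\Lambda_t)=t$ and $\sigma(\Lambda_t)=1$, such that for all compact $K\subseteq\Lambda_t$ and open $U\supseteq\overline\Lambda_t$,
\[
\P\bigl\{K\cap V_n\subseteq A^n_{\lfloor a_nt\rfloor}\subseteq U\bigr\}\to1.
\]
\end{itemize}
Put $\psi_{t,f}:=H_{\Lambda_t}f-\sigma(H_{\Lambda_t}f)$, and let $\Phi$ be the centred Gaussian field with
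\begin{equation}\label{e:cov}
\Cov\bigl(\Phi_s(f),\Phi_t(g)\bigr)=\int_{\Lambda_{s\wedge t}}\psi_{s,f}\,\psi_{t,g}\,\mathrm d\nu .
\end{equation}
\begin{enumerate}
\item[(i)] For $i=1,\dots,p$ let $t_i\in\mathcal T$, and let $f^i_n$ converge to $f^i$ near $\Lambda_{t_i}$. Then
\[
\Bigl(\frac{f^i_n(A^n_{\lfloor a_nt_i\rfloor})-\E f^i_n(A^n_{\lfloor a_nt_i\rfloor})}{\sqrt{a_n}}\Bigr)_{i\le p}
\Longrightarrow\bigl(\Phi_{t_i}(f^i)\bigr)_{i\le p}.
\]
\item[(ii)] If $f^i_n$ is harmonic for $X^n$ at all sites in a fixed neighbourhood of $\overline\Lambda_{t_i}$, then its mean in (i) may be replaced by $\lfloor a_nt_i\rfloor\,\sigma_n(f^i_n)$.
\end{enumerate}
\end{theorem}

Thus $\Phi_t$ is obtained by sweeping a white noise of intensity $\nu$ from $\Lambda_t$ to $\partial\Lambda_t$, with its total mass compensated at the source.

\begin{example}[Percolation clusters]
Let $X$ be simple random walk on the infinite cluster of supercritical bond percolation on $\Z^d$. The known shape theorem and quenched invariance principle give (A1)--(A3). Hence in almost every environment the fluctuations converge to the field found for $\Z^d$ in \cite{JLS14a}, up to the density of the cluster and a constant mode. See Subsection~\ref{S:perc}.
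\end{example}

We turn to mated-CRT maps, in the setting of \cite{BG24}. Fix $\gamma\in(0,2)$. Let $h$ be the field of a $\gamma$-quantum cone, with Liouville measure $\mu_h$. Let $\eta\colon\R\to\C$ be an independent space-filling $\mathrm{SLE}_{16/\gamma^2}$, parametrized by $\mu_h$-mass with $\eta(0)=0$. The mated-CRT map with cell size $\eps$ is the adjacency graph of the cells $\eta([a-\eps,a])$, $a\in\eps\Z$. We place the vertex $a$ at $\eta(a)$ and write $V_\eps$ for the vertex set. Let $(A^\eps_k)_{k\ge0}$ be IDLA for simple random walk on this graph, with source $\delta_0$. By \cite{BG24}, $A^\eps_{\lfloor t/\eps\rfloor}$ converges to the \emph{harmonic ball} $\Lambda_t$ of $\mu_h$-mass $t$. Put
\[
\Phi^\eps_t(f):=\sqrt\eps\,\Bigl(f(A^\eps_{\lfloor t/\eps\rfloor})-\E\bigl[f(A^\eps_{\lfloor t/\eps\rfloor})\bigm|h,\eta\bigr]\Bigr).
\]
Given $(h,\eta)$, let $\Phi$ be the field \eqref{e:cov} for $\nu=\mu_h$, $\sigma=\delta_0$ and planar Brownian motion. By \emph{quenched convergence} we mean convergence in probability of the conditional laws given $(h,\eta)$.

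\begin{theorem}[Fluctuations on mated-CRT maps]\label{T:3}
Let $\gamma\in(0,2)$ and $\eps\to0$.
\begin{enumerate}
\item[(i)] For $t_1,\dots,t_p>0$ and $f^1,\dots,f^p\in C_b(\C)$, the vector $(\Phi^\eps_{t_i}(f^i))_{i\le p}$ converges to $(\Phi_{t_i}(f^i))_{i\le p}$ in the quenched sense. The fields $(\Phi^\eps_{t_i})_{i\le p}$ converge in the same sense in $H^{-r}_{\mathrm{loc}}(\C)^p$, for every $r>1$.
\item[(ii)] Let $t>0$, let $U$ be a bounded open set with smooth boundary, and let $f\in C_b(\C)$ be harmonic in $U$. Let $f_\eps:=H_{U\cap V_\eps}f$ be its discrete harmonic approximation. On the event $\{\overline\Lambda_t\subseteq U\}$,
\[
\sqrt\eps\sum_{x\in A^\eps_{\lfloor t/\eps\rfloor}}\bigl(f_\eps(x)-f_\eps(0)\bigr)
\]
converges in the quenched sense to $\Phi_t(f)$, which has variance $\int_{\Lambda_t}(f-f(0))^2\,\mathrm d\mu_h$.
\end{enumerate}
\end{theorem}

\begin{remark}[The centring]
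Part (ii) is the analogue of \cite[Theorem~1.4]{JLS14a}. The divisible sandpile, which is the discrete harmonic ball, has the mean value property. So (ii) describes the difference between the cluster and the discrete harmonic ball. Its test functions determine $\Phi_t$, because $\Phi_t(H_Uf)\to\Phi_t(f)$ in conditional $L^2$ as $U\downarrow\overline\Lambda_t$, by Proposition~\ref{P:stable}.

Theorem~\ref{T:3} answers the question of \cite{BG24} for the randomness of the growth on a given map. It does not describe the deviation of the conditional mean from the continuum set $\Lambda_t$. That deviation is a function of the map and its embedding alone, and we do not study it.
\end{remark}

The proofs start from the Doob martingale of $F$, whose increments can be computed with the abelian property. The difficulty is that its conditional variances are nonlinear functions of the cluster. To show that they concentrate, we couple a cluster for which the conditional variance is large with one for which it is small, so that the two differ in about $\sqrt n$ sites. A probe cannot tell such clusters apart by much, because any of these sites that it is likely to visit would be filled by $\ell\gg\sqrt n$ further particles. This bounds the difference of the two variances by the modulus and by an increment of a bounded increasing sequence. These increments are small on average.

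Section~\ref{S:mart} contains the martingale decomposition, and Section~\ref{S:coupling} the coupling estimates. In Section~\ref{S:conc} we prove that the quadratic variation concentrates. In Section~\ref{S:ident} we compute its limit under (A1)--(A3) and show that harmonic balls are stable. The theorems are proved in Section~\ref{S:proofs}. Examples and a comparison with earlier work follow in Section~\ref{S:examples}.

\section{The cluster process and its martingale}\label{S:mart}

In this section we write a linear statistic as a sum of martingale differences, each of which is a harmonic function evaluated at the newest site.

\subsection{The set-up}
For $x\in V$ let $T_x$ be the Markov kernel on finite subsets of $V$ for which $T_x(A,\cdot)$ is the law of $A\cup\{X_{\tau_A}\}$ under $\P^x$. If $x\notin A$, it just adds $x$. The transition kernel of IDLA is $T:=\sum_x\sigma(x)T_x$. Let $\cF_k$ be the $\sigma$-field generated by $A_0,\dots,A_k$. For $|A|=k$ we write $\E_A$ for the expectation under which $(A_j)_{j\ge k}$ starts from $A_k=A$ and $X$ is an independent probe.

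The following is due to Diaconis and Fulton \cite{DF91}. We include the short proof.

\begin{lemma}[Abelian property]\label{L:abel}
The kernels $T_x$, $x\in V$, commute with each other, and hence with $T$.
\end{lemma}

\begin{proof}
Write $H_B(x,z):=\P^x\{X_{\tau_B}=z\}$. For distinct $z,z'\notin A$, the strong Markov property shows that $T_xT_y(A,A\cup\{z,z'\})$ equals
\begin{multline*}
H_A(x,z)\bigl(H_A(y,z')+H_A(y,z)H_{A\cup\{z\}}(z,z')\bigr)\\
+H_A(x,z')\bigl(H_A(y,z)+H_A(y,z')H_{A\cup\{z'\}}(z',z)\bigr).
\end{multline*}
This is symmetric in $x$ and $y$.
\end{proof}

\subsection{The martingale decomposition}
Let $F$ be as in \eqref{e:F}. For $0\le k<n$ and $|A|=k$ define
\[
g_k(A,z):=\sum_{m=k+1}^n\E_A\bigl[H_{A_{m-1}}f_m(z)\bigr],\qquad
v_k(A):=\Var\bigl(g_k(A,X_{\tau_A})\bigr),
\]
where $X$ has initial law $\sigma$. Note that $|g_k|\le1$ and $0\le v_k\le1$.

\begin{proposition}[Martingale increments]\label{P:mart}
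The increments $\Delta_{k+1}:=\E[F|\cF_{k+1}]-\E[F|\cF_k]$, $0\le k<n$, are given by
\begin{equation}\label{e:Delta}
\Delta_{k+1}=g_k(A_k,Z_{k+1})-\sigma\bigl(g_k(A_k,\cdot)\bigr).
\end{equation}
In particular $|\Delta_{k+1}|\le2$, $\E[\Delta_{k+1}^2|\cF_k]=v_k(A_k)$, and $\Var F\le n$.
\end{proposition}

\begin{proof}
The terms of $F$ with $m\le k$ are $\cF_k$-measurable. Let $m>k$ and $z\notin A_k$, and regard $f_m$ as a function of sets. Then $(T_zf_m)(B)=f_m(B)+H_Bf_m(z)$. On the event $\{Z_{k+1}=z\}$, Lemma~\ref{L:abel} gives
\begin{align*}
\E[f_m(A_m)|\cF_{k+1}]&=(T_zT^{m-k-1}f_m)(A_k)=(T^{m-k-1}T_zf_m)(A_k)\\
&=\E_{A_k}[f_m(A_{m-1})]+\E_{A_k}[H_{A_{m-1}}f_m(z)].
\end{align*}
Hence $\E[F|\cF_{k+1}]-g_k(A_k,Z_{k+1})$ is $\cF_k$-measurable. Since $H_AH_B=H_B$ for $A\subseteq B$, the conditional mean of $g_k(A_k,Z_{k+1})$ given $\cF_k$ is $\sigma(g_k(A_k,\cdot))$. This proves \eqref{e:Delta}, and the other claims follow.
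\end{proof}

\section{Preliminaries on coupling clusters}\label{S:coupling}

Equip the subsets of $V$ of size $k$ with the metric
\[
\rho(A,A'):=|A\setminus A'|=|A'\setminus A|.
\]
This section provides two facts. Two halves of the law of $A_k$ can be coupled at mean distance at most $\sqrt k$, and a probe hardly notices a difference of this size.

\subsection{Contraction and transport}

\begin{proposition}[Coupling two halves]\label{P:transport}
Let $\pi$ be the law of $A_k$, and let $v$ be a bounded function on sets of size $k$. There are random sets $A,A'$ of size $k$, whose laws add up to $2\pi$, such that
\[
\E\rho(A,A')\le\sqrt k\qquad\text{and}\qquad \E\bigl|v(A_k)-\E v(A_k)\bigr|\le\E\bigl[v(A)-v(A')\bigr].
\]
\end{proposition}

The proof uses the link between contracting couplings, concentration and transport distances, which goes back to Marton \cite{Mar96}. A closely related use of the abelian property, combined with the Efron--Stein inequality, appears in \cite{BSY26}.

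\begin{lemma}[Contraction]\label{L:contract}
If $|A|=|A'|$, then $T(A,\cdot)$ and $T(A',\cdot)$ have a coupling $(B,B')$ with $\rho(B,B')\le\rho(A,A')$.
\end{lemma}

\begin{proof}
Put $C:=A\cap A'$ and $A\setminus C=\{x_1,\dots,x_r\}$, so that $r=\rho(A,A')$. By Lemma~\ref{L:abel},
\[
T(A,\cdot)=T_{x_1}\cdots T_{x_r}T(C,\cdot)=T\,T_{x_1}\cdots T_{x_r}(C,\cdot).
\]
The same holds for $A'$. So we may sample one set from $T(C,\cdot)$ and obtain each of $B$ and $B'$ by adding $r$ sites to it.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:transport}]
Let $G$ be $1$-Lipschitz for $\rho$ on sets of size $k$. By Lemma~\ref{L:contract}, $T^{k-j}G$ is $1$-Lipschitz on sets of size $j$. Given $A_j$, the possible values of $A_{j+1}$ have mutual distance at most one. So each increment of the martingale $(T^{k-j}G)(A_j)$ lies conditionally in an interval of length one, and
\begin{equation}\label{e:var}
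\Var G(A_k)\le k/4.
\end{equation}

Let $q$ be a median of $v$ under $\pi$. Choose a function $\theta$ with values in $[-1,1]$ such that $\theta=\operatorname{sign}(v-q)$ on $\{v\ne q\}$ and $\pi(\theta)=0$. Then $\pi^\pm:=(1\pm\theta)\pi$ are probability measures with sum $2\pi$, and
\[
\pi^+(v)-\pi^-(v)=2\pi(|v-q|)\ge\pi\bigl(|v-\pi(v)|\bigr).
\]
For $1$-Lipschitz $G$, \eqref{e:var} gives $\pi^+(G)-\pi^-(G)=2\pi\bigl(\theta\,(G-\pi(G))\bigr)\le\sqrt k$. By Kantorovich--Rubinstein duality, $\pi^+$ and $\pi^-$ have a coupling $(A,A')$ with $\E\rho(A,A')\le\sqrt k$.
\end{proof}

\subsection{Catching up}
Adding $\ell$ particles to $A'$ need not produce a set that contains $A$. From the point of view of a probe, however, it nearly does. The argument trades hitting probabilities against numbers of filled sites, an idea used in the opposite direction in \cite{DLYY13}.

\begin{lemma}[Catching up]\label{L:catch}
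Let $A,A'$ be finite sets. Let $B_j$ be obtained from $B_0=A'$ by adding $j$ particles from the source, and let $X$ be a probe. Then
\[
\P\{\tau_{B_\ell}<\tau_A\}\le|A\setminus A'|/\ell.
\]
\end{lemma}

\begin{proof}
The numbers $p_j:=\P\{\tau_{B_j}<\tau_A\}$ are non-increasing in $j$. The pair formed by $B_j$ and the walk of particle $j+1$ has the same law as $(B_j,X)$. If this walk leaves $B_j$ strictly before it leaves $A$, it settles in $A\setminus A'$. Different particles settle at different sites. Hence $\ell p_\ell\le\sum_{j<\ell}p_j\le|A\setminus A'|$.
\end{proof}

\section{Concentration of the quadratic variation}\label{S:conc}

We keep the notation of Theorem~\ref{T:1} and put $Q:=\frac1n\sum_{k=0}^{n-1}v_k(A_k)$, so that $\E Q=\Gamma$. This section is devoted to the following estimate.

\begin{proposition}[Concentration]\label{P:conc}
We have
\[
\E|Q-\Gamma|\le8\omega+\frac{17\sqrt n}{\ell}+\frac{2\ell}{n}.
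\]
\end{proposition}

We first express $v_k$ through the probe. Put
\[
Y_k:=\sum_{m=k+1}^nf_m(X_{\tau_{m-1}}),
\]
so that $|Y_k|\le1$. Let $\cG_j$ be generated by the clusters up to $A_j$ and by the probe stopped at $\tau_j$. These $\sigma$-fields increase with $j$. For $|A|=k$, the strong Markov property of the probe and its independence of the clusters give
\begin{equation}\label{e:probe}
\E_A[Y_k|\cG_k]=g_k(A,X_{\tau_A}).
\end{equation}
Thus $v_k(A)$ is the variance of $\E_A[Y_k|\cG_k]$. We will need two non-negative error terms,
\begin{align*}
b_k(A)&:=\E_A\bigl[\E_A[Y_k|\cG_{k+\ell}]^2\bigr]-\E_A\bigl[\E_A[Y_k|\cG_k]^2\bigr],\\
c_k(A)&:=\sum_{m=k+1}^n\E_A[O_m(f_m,\ell)].
\end{align*}

\begin{lemma}[Size of the error terms]\label{L:errors}
We have $\E c_k(A_k)\le\omega$ for each $k$, and $\sum_{k=0}^{n-1}\E b_k(A_k)\le\ell$.
\end{lemma}

\begin{proof}
The first bound follows from the Markov property of the clusters. For the second, let $M_j:=\E[Y_0|\cG_j]$, a martingale bounded by one. By the same Markov property, and since $Y_0-Y_k$ is $\cG_k$-measurable,
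\begin{align*}
\E b_k(A_k)&=\E\bigl[(\E[Y_k|\cG_{k+\ell}]-\E[Y_k|\cG_k])^2\bigr]\\
&=\E\bigl[(M_{k+\ell}-M_k)^2\bigr]=\E M_{k+\ell}^2-\E M_k^2 .
\end{align*}
The sum over $k<n$ equals $\sum_{j<\ell}(\E M_{n+j}^2-\E M_j^2)\le\ell$.
\end{proof}

\begin{lemma}[Comparison of two clusters]\label{L:compare}
If $|A|=|A'|=k<n$, then
\[
v_k(A)-v_k(A')\le4c_k(A)+4c_k(A')+b_k(A')+17\rho(A,A')/\ell .
\]
\end{lemma}

\begin{proof}
Put $r:=\rho(A,A')$. Iterating Lemma~\ref{L:contract} gives a Markov chain $(A_j,A'_j)_{j\ge k}$, started at $(A,A')$, with $\rho(A_j,A_j')\le r$ for all $j$. Given its state at any time, each coordinate continues as IDLA. Let $X$ be one probe, independent of this chain. Primes denote quantities built from $(A'_j)_{j\ge k}$ and $X$.

\emph{Step 1: $Y_k$ and $Y_k'$ are close.} Fix $m>k$. Condition on $(A_{m-1},A'_{m-1})$ and apply Lemma~\ref{L:catch} twice. Outside an event of probability at most $2r/\ell$ we get
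\[
\tau'_{m-1}\le\tau_{m-1+\ell}\qquad\text{and}\qquad\tau_{m-1}\le\tau'_{m-1+\ell}.
\]
In that case $\tau'_{m-1}\in[\tau_{m-1},\tau_{m-1+\ell}]$ or $\tau_{m-1}\in[\tau'_{m-1},\tau'_{m-1+\ell}]$, and so
\[
\bigl|f_m(X_{\tau_{m-1}})-f_m(X_{\tau'_{m-1}})\bigr|\le O_m(f_m,\ell)+O'_m(f_m,\ell).
\]
The left side never exceeds $2\|f_m\|$. Summing over $m$,
\begin{equation}\label{e:step1}
\E|Y_k-Y_k'|\le c_k(A)+c_k(A')+4r/\ell .
\end{equation}

\emph{Step 2: changing the variable.} Let $\mathcal X$ be generated by the probe stopped at $\tau_A$. By \eqref{e:probe}, $v_k(A)=\Var\E[Y_k|\mathcal X]$. Any two variables $\xi,\xi'$ bounded by one satisfy $|\Var\xi-\Var\xi'|\le4\E|\xi-\xi'|$. Therefore
\begin{equation}\label{e:step2}
v_k(A)\le\Var\E[Y_k'|\mathcal X]+4\E|Y_k-Y_k'|.
\end{equation}

\emph{Step 3: changing the stopping time.} Let $\cH_s$ be generated by $A'_k,\dots,A'_{k+\ell}$ and $X_0,\dots,X_s$, and put $N_s:=\E[Y'_k|\cH_s]$. Both $\tau_A$ and $\tau^+:=\tau'_{k+\ell}$ are finite stopping times for $(\cH_s)$. We have $\mathcal X\subseteq\cH_{\tau_A\vee\tau^+}$ and $\cH_{\tau^+}=\cG'_{k+\ell}$. By Jensen's inequality, the bound $|N|\le1$, and Lemma~\ref{L:catch},
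\begin{align*}
\E\bigl[\E[Y_k'|\mathcal X]^2\bigr]\le\E N^2_{\tau_A\vee\tau^+}
&\le\E N_{\tau^+}^2+\P\{\tau^+<\tau_A\}\\
&\le\E\bigl[\E[Y'_k|\cG'_k]^2\bigr]+b_k(A')+r/\ell .
\end{align*}
Subtract $(\E Y_k')^2$ and use \eqref{e:probe} for $A'$. This gives
\[
\Var\E[Y_k'|\mathcal X]\le v_k(A')+b_k(A')+r/\ell .
\]
Together with \eqref{e:step1} and \eqref{e:step2}, this is the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:conc}]
Apply Proposition~\ref{P:transport} to $v_k$, and insert the resulting pair into Lemma~\ref{L:compare}. The two laws add up to twice the law of $A_k$, and $b_k\ge0$. Hence
\[
\E\bigl|v_k(A_k)-\E v_k(A_k)\bigr|\le8\E c_k(A_k)+2\E b_k(A_k)+17\sqrt n/\ell .
\]
Now average over $k<n$ and use Lemma~\ref{L:errors}.
\end{proof}

\section{Identifying the limit}\label{S:ident}

In Subsection~\ref{S:qv} we compute the limit of the quadratic variation in the setting of Theorem~\ref{T:2}. In Subsection~\ref{S:stable} we check that harmonic balls are stable, as (A3) requires.

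\subsection{The limit of the quadratic variation}\label{S:qv}
Assume (A1)--(A3), and let $t_i$, $f^i_n$ and $f^i$ be as in Theorem~\ref{T:2}, with $\sum_i\|f_n^i\|\le1$. We omit the index $n$ from the clusters. Put $m_i:=\lfloor a_nt_i\rfloor$ and
\begin{equation}\label{e:Fn}
F_n:=\sum_{i=1}^pf^i_n(A_{m_i+1}).
\end{equation}
By Proposition~\ref{P:mart}, the martingale increments of $F_n$ are
\begin{equation}\label{e:Deltan}
\Delta_{k+1}=\sum_{i:\,k\le m_i}\bigl(g^i_k(Z_{k+1})-\sigma_n(g_k^i)\bigr),\qquad
g^i_k(z):=\E\bigl[H_{A_{m_i}}f^i_n(z)\bigm|\cF_k\bigr].
\end{equation}

\begin{proposition}[Limiting variance]\label{P:qv}
As $n\to\infty$,
\[
a_n^{-1}\sum_k\E[\Delta_{k+1}^2|\cF_k]\to\Var\Bigl(\sum_i\Phi_{t_i}(f^i)\Bigr)\qquad\text{in }L^1.
\]
\end{proposition}

The proof needs the convergence of exit distributions.

\begin{lemma}[Exit distributions]\label{L:exit}
Assume (A2). Let $\Lambda$ be stable, and let $f_n$ converge to $f$ near $\Lambda$. Let $B_n\subseteq V_n$ be finite sets such that, for all compact $K\subseteq\Lambda$ and open $U\supseteq\overline\Lambda$, eventually $K\cap V_n\subseteq B_n\subseteq U$. Then for every compact $K\subseteq\Lambda$,
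\[
\sup_{K\cap V_n'}|H_{B_n}f_n-H_\Lambda f|\to0.
\]
\end{lemma}

\begin{proof}
As $K$ is compact and $H_\Lambda f$ is continuous on it, it suffices to show $H_{B_n}f_n(x_n)\to H_\Lambda f(x)$ whenever $x_n\in V_n'$ converge to $x\in K$ along a subsequence. Take the coupling of (A2). Put $\tau:=\tau_\Lambda$, and take the time changes $\lambda_n$ on $[0,\tau+1]$. Let $u_n$ be the first $u$ with $X^n_{\lfloor\lambda_n(u)\rfloor}\notin B_n$.

Let $0<\delta<\tau\wedge1$. The set $X^\infty([0,\tau-\delta])$ is a compact subset of $\Lambda$, so $u_n\ge\tau-\delta$ for large $n$. By stability there is $u\le\tau+\delta$ with $X^\infty_u\notin\overline\Lambda$, so $u_n\le\tau+\delta$ for large $n$. Thus $u_n\to\tau$. Since $\lambda_n$ is continuous, $X^n_{\lfloor\lambda_n(u_n)\rfloor}$ is the exit point of $X^n$ from $B_n$. It converges to $X^\infty_\tau\in\overline\Lambda$, and bounded convergence finishes the proof.
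\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:qv}]
Put $u^i:=H_{\Lambda_{t_i}}f^i$ and $\psi^i:=u^i-\sigma(u^i)$. Below, $C$ is a constant that depends only on the bounds on the test functions. Fix $i$ and a compact set $K\subseteq\Lambda_{t_i}$, with interior $K^\circ$, and write $K_n:=K\cap V_n'$.

By (A3) there are $\delta_n\to0$ such that, with probability tending to one,
\[
\{x\in V_n:d(x,E\setminus\Lambda_{t_i})\ge\delta_n\}\subseteq A_{m_i}\subseteq\{x:d(x,\Lambda_{t_i})\le\delta_n\}.
\]
Lemma~\ref{L:exit} applies to every sequence of sets between these bounds, and hence uniformly to all of them. Therefore
\[
\beta_n:=\E\sup_{K_n}\bigl|H_{A_{m_i}}f^i_n-u^i\bigr|\to0 .
\]
By Jensen's inequality, $\E\sup_{K_n}|g^i_k-u^i|\le\beta_n$ for all $k\le m_i$. It follows that
\begin{align*}
\sum_{k\le m_i}\E\bigl|g^i_k(Z_{k+1})-u^i(Z_{k+1})\bigr|&\le(m_i+1)\beta_n+C\,\E|A_{m_i+1}\setminus K_n|,\\
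\max_{k\le m_i}\E\bigl|\sigma_n(g^i_k)-\sigma_n(u^i)\bigr|&\le\beta_n+C\sigma_n(V_n\setminus K_n).
\end{align*}
By (A1)--(A3),
\[
\limsup_n\frac{\E|A_{m_i+1}\setminus K_n|}{a_n}\le t_i-\nu(K^\circ),\qquad
\limsup_n\sigma_n(V_n\setminus K_n)\le1-\sigma(K^\circ).
\]
Both bounds tend to zero as $K^\circ\uparrow\Lambda_{t_i}$. Also $\sigma_n(u^i)\to\sigma(u^i)$, since $u^i$ is bounded and continuous $\sigma$-almost everywhere. In view of \eqref{e:Deltan} we have shown that
\[
a_n^{-1}\sum_k\E\Bigl|\Delta_{k+1}-\sum_{i:\,k\le m_i}\psi^i(Z_{k+1})\Bigr|\to0 .
\]
All terms are bounded, so
\begin{equation}\label{e:squares}
a_n^{-1}\sum_k\Delta_{k+1}^2-\sum_{i,j}a_n^{-1}(\psi^i\psi^j)(A_{(m_i\wedge m_j)+1})\to0\qquad\text{in }L^1.
\end{equation}

Fix $i,j$, and put $t:=t_i\wedge t_j$, $m:=m_i\wedge m_j$ and $\psi:=\psi^i\psi^j$. The function $\psi$ is bounded, and it is continuous on $\Lambda_t$. Let $\chi\colon E\to[0,1]$ be continuous with compact support in $\Lambda_t$. By (A1) and (A3), in probability,
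\[
a_n^{-1}(\chi\psi)(A_{m+1})\to\nu(\chi\psi),\qquad a_n^{-1}(1-\chi)(A_{m+1})\to t-\nu(\chi).
\]
Letting $\chi\uparrow\one_{\Lambda_t}$ gives $a_n^{-1}\psi(A_{m+1})\to\int_{\Lambda_t}\psi\,\mathrm d\nu$ in probability, and by boundedness in $L^1$. With \eqref{e:squares} and \eqref{e:cov}, this shows that $a_n^{-1}\sum_k\Delta_{k+1}^2$ has the asserted limit. Finally, the variables $\Delta_{k+1}^2-\E[\Delta_{k+1}^2|\cF_k]$ are bounded and orthogonal, so their sum has $L^2$-norm $O(\sqrt{a_n})$.
\end{proof}

\subsection{Stability of harmonic balls}\label{S:stable}
Typical harmonic balls are not Lipschitz domains \cite{BG22}, so their stability needs an argument. We use the following facts. They are proved in \cite{BG22} (Theorem~1.1 and the construction behind it) and carried over to the quantum cone in \cite[Section~2]{BG24}.
\begin{itemize}
\item[(H1)] Almost surely the sets $\Lambda_t$, $t>0$, are bounded, open and connected, contain $0$, and increase with $t$. Moreover $\mu_h(\Lambda_t)=t$ and $\mu_h(\partial\Lambda_t)=0$.
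\item[(H2)] Almost surely, for all $t$, the potential $p_t(z):=\int_{\Lambda_t}\log|z-y|\,\mu_h(\mathrm dy)$ is continuous on $\C$. The function $w_t(z):=p_t(z)-t\log|z|$ is non-negative and vanishes outside $\Lambda_t$. (Up to a constant factor, $w_t$ is the solution of the obstacle problem that defines $\Lambda_t$.)
\item[(H3)] For each $b>0$ there is a random $R_b>0$ such that $(R_b^{-1}\Lambda_{bt})_{t>0}$ has the same law as $(\Lambda_t)_{t>0}$.
\end{itemize}

\begin{proposition}[Harmonic balls are stable]\label{P:stable}
For each fixed $t>0$, the set $\Lambda_t$ is almost surely stable for planar Brownian motion.
\end{proposition}

\begin{proof}
Fix $h$ such that (H1) and (H2) hold, and let $W$ be a planar Brownian motion. For a bounded set $D$ with $0$ in its interior, and $z\ne0$, put
\[
G_D(z):=\E^z\bigl[\log|W_{\tau_D}|\bigr]-\log|z|.
\]
If $D$ is open, this is its Green function with pole at $0$, and $\int G_D(z)\,\mathrm dz=\pi\,\E^0[\tau_D]$. The same identity holds for compact $D$, because the exit times from the open $\delta$-neighbourhoods of $D$ decrease to $\tau_D$ as $\delta\downarrow0$.

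Let $s<t$, and put $p:=p_t-p_s$ and $w:=w_t-w_s=p-(t-s)\log|\cdot|$. The function $p$ is continuous and subharmonic. It is the potential of the restriction of $\mu_h$ to $\Lambda_t\setminus\Lambda_s$, which gives no mass to $\overline\Lambda_s$. For $y\notin\overline\Lambda_s$ the function $\log|\cdot-y|$ is harmonic near $\overline\Lambda_s$. So by Fubini's theorem and subharmonicity,
\[
\E^z\bigl[p(W_{\tau_{\overline\Lambda_s}})\bigr]=p(z)\le\E^z\bigl[p(W_{\tau_{\Lambda_t}})\bigr].
\]
By (H2), $w\ge0$ outside $\Lambda_s$ and $w=0$ outside $\Lambda_t$. Hence
\[
(t-s)\,\E^z\bigl[\log|W_{\tau_{\overline\Lambda_s}}|\bigr]\le p(z)\le(t-s)\,\E^z\bigl[\log|W_{\tau_{\Lambda_t}}|\bigr],
\]
and so $G_{\overline\Lambda_s}\le G_{\Lambda_t}$. Put $e(t):=\E^0[\tau_{\Lambda_t}]$. Integrating over $z$ gives
\[
e(s)\le\E^0[\tau_{\overline\Lambda_s}]\le e(t)\qquad\text{for all }s<t.
\]

If $e$ is continuous at $s$, it follows that $\P^0\{\tau_{\Lambda_s}<\tau_{\overline\Lambda_s}\}=0$. The function $x\mapsto\P^x\{\tau_{\Lambda_s}<\tau_{\overline\Lambda_s}\}$ is non-negative and harmonic on the connected set $\Lambda_s$, so it vanishes on $\Lambda_s$. Each $H_{\Lambda_s}f$ is harmonic, and hence continuous, on $\Lambda_s$. Thus $\Lambda_s$ is stable.

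Now let $h$ be random. The process $e$ is non-decreasing, so there are at most countably many $t$ at which it is discontinuous with positive probability. By (H3) and Brownian scaling, this probability does not depend on $t$. It is therefore zero.
\end{proof}

\section{Proofs of Theorems~\ref{T:1}--\ref{T:3}}\label{S:proofs}

It remains to pass from the quadratic variation to the normal law. We use a standard form of Lindeberg's method (compare \cite{Bol82}), which we prove in order to have explicit constants.

\begin{lemma}[Normal approximation of martingales]\label{L:lind}
Let $\Delta_1,\dots,\Delta_n$ be martingale differences with $|\Delta_k|\le2$ and $\E[\Delta_k^2|\cF_{k-1}]\le1$. Put
\[
S_k:=\frac1{\sqrt n}\sum_{j\le k}\Delta_j,\qquad Q_k:=\frac1n\sum_{j\le k}\E[\Delta_j^2|\cF_{j-1}],\qquad\Gamma:=\E Q_n .
\]
Then for $\varphi$ as in Theorem~\ref{T:1},
\[
\bigl|\E\varphi(S_n)-\E\varphi(\sqrt\Gamma\,\cN)\bigr|\le\Bigl(\frac12\E|Q_n-\Gamma|+\frac1n\Bigr)\|\varphi''\|+\frac{\|\varphi'''\|}{\sqrt n}.
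\]
\end{lemma}

\begin{proof}
Let $\kappa:=\max\{k\le n:Q_k\le\Gamma\}$. Then $\{\kappa\ge k\}\in\cF_{k-1}$, so $\kappa$ is a stopping time. Put $u(x,r):=\E\varphi(x+\sqrt r\,\cN)$, and take $\cN$ independent of the martingale. Given $\cF_{k-1}$, the variables $\Delta_k/\sqrt n$ and $\sqrt{Q_k-Q_{k-1}}\,\cN$ have the same first two moments, and their absolute third moments are at most $2n^{-3/2}$. Taylor's formula for $u(\cdot,\Gamma-Q_k)$ shows that on $\{\kappa\ge k\}$,
\[
\bigl|\E[u(S_k,\Gamma-Q_k)|\cF_{k-1}]-u(S_{k-1},\Gamma-Q_{k-1})\bigr|\le n^{-3/2}\|\varphi'''\|.
\]
Summing over $k$ gives $|\E u(S_\kappa,\Gamma-Q_\kappa)-u(0,\Gamma)|\le n^{-1/2}\|\varphi'''\|$. By Taylor's formula and optional stopping,
\begin{align*}
\bigl|\E u(S_\kappa,\Gamma-Q_\kappa)-\E\varphi(S_\kappa)\bigr|&\le\tfrac12\|\varphi''\|\,\E[\Gamma-Q_\kappa],\\
\bigl|\E\varphi(S_n)-\E\varphi(S_\kappa)\bigr|&\le\tfrac12\|\varphi''\|\,\E[Q_n-Q_\kappa].
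\end{align*}
Either $\kappa=n$ or $Q_\kappa>\Gamma-1/n$. In both cases $(\Gamma-Q_\kappa)+(Q_n-Q_\kappa)\le|Q_n-\Gamma|+2/n$.
\end{proof}

\subsection{Arbitrary chains}

\begin{proof}[Proof of Theorem~\ref{T:1}]
By Proposition~\ref{P:mart}, $\Gamma\le1$, and Lemma~\ref{L:lind} applies with $S_n=(F-\E F)/\sqrt n$ and $Q_n=Q$. By Proposition~\ref{P:conc},
\[
\frac12\E|Q-\Gamma|+\frac1n\le4\omega+\frac{9\sqrt n}{\ell}+\frac{2\ell}{n}.\qedhere
\]
\end{proof}

\subsection{Converging chains}

\begin{proof}[Proof of Theorem~\ref{T:2}]
(i) By the Cram\'er--Wold device it suffices to treat the sum of the coordinates, with $\sum_i\|f^i_n\|\le1$. The statistic $\sum_if^i_n(A_{m_i})$ differs from $F_n$ in \eqref{e:Fn} by at most one. So the claim follows from Proposition~\ref{P:qv} and Lemma~\ref{L:lind}, applied to the $\max_im_i+1$ increments \eqref{e:Deltan}.

(ii) We may take $p=1$ and drop the index $i$. Let $U\supseteq\overline\Lambda_t$ be an open set at whose sites $f_n$ is harmonic, and put $q_n:=\P\{A_m\not\subseteq U\}$. By (A3), $q_n\to0$. If $A\subseteq U$ is finite, then $H_Af_n=f_n$ by optional stopping. Consequently
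\[
\Delta'_{k+1}:=\bigl(f_n(Z_{k+1})-\sigma_n(f_n)\bigr)\one_{\{A_k\subseteq U\}},\qquad k\le m,
\]
are martingale differences, and $\E\|g_k-f_n\|\le2q_n$. This gives $\E|\Delta_{k+1}-\Delta'_{k+1}|\le6q_n$. Since $|\Delta_{k+1}-\Delta'_{k+1}|\le4$, orthogonality yields
\[
\E\Bigl[\Bigl(\sum_{k\le m}(\Delta'_{k+1}-\Delta_{k+1})\Bigr)^2\Bigr]\le24(m+1)q_n=o(a_n).
\]
On the event $\{A_m\subseteq U\}$ the sum equals the constant $\E f_n(A_{m+1})-(m+1)\sigma_n(f_n)$. This constant is therefore $o(\sqrt{a_n})$, and so is $\E f_n(A_m)-m\sigma_n(f_n)$.
\end{proof}

\subsection{Mated-CRT maps}
Besides (H1)--(H3) we use two published results.
\begin{itemize}
\item[(M1)] (\cite[Theorem~3.4]{GMS21}) For $z\in\C$ consider the conditional law, given $(h,\eta)$, of the linearly interpolated walk started at the vertex whose cell contains $z$. Its Prokhorov distance to the law of Brownian motion from $z$, for the local metric on curves modulo time parametrization, tends to zero in probability, uniformly over $z$ in compact sets.
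\item[(M2)] (\cite{BG24}) Let $t,\delta>0$. With probability tending to one, the union of the cells of $A^\eps_{\lfloor t/\eps\rfloor}$ contains $\{z:d(z,\C\setminus\Lambda_t)\ge\delta\}$ and is contained in $\{z:d(z,\Lambda_t)\le\delta\}$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{T:3}]
Fix the times $t_1,\dots,t_p$. Every sequence of values of $\eps$ tending to zero has a subsequence $(\eps_n)$ along which, almost surely, two things hold. The convergence in (M1) takes place for all compact sets, and the conditional probabilities of the events in (M2) tend to one for all $t_i$ and all $\delta$. It suffices to prove almost sure convergence of the conditional laws along $(\eps_n)$. We fix $(h,\eta)$ and check the hypotheses of Theorem~\ref{T:2} with $a_n=1/\eps_n$, $V_n'=V_n=V_{\eps_n}$ and $\sigma_n=\delta_0$.

The curve $\eta$ is continuous and tends to infinity in both directions. So the cells that meet a given compact set have diameters tending to zero uniformly. The cells cover $\C$, have mass $\eps_n$, and overlap only in $\mu_h$-null sets. This gives (A1) with $\nu=\mu_h$. As the cells are small, (A2) follows from (M1) and Skorokhod's representation theorem.

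Let $K\subseteq\Lambda_{t_i}$ be compact. For some $\delta>0$ and all large $n$, the cell of every vertex in $K$ lies in the inner set of (M2). No cell is covered by the other cells. So on the event in (M2) every such vertex belongs to the cluster. The outer inclusion in (A3) is immediate from (M2). The remaining requirements of (A3) are (H1) and Proposition~\ref{P:stable}. Theorem~\ref{T:2}(i) now gives the first claim of (i).

By Proposition~\ref{P:mart}, the conditional variance of $\Phi^\eps_t(f)$ is at most $t\|f\|^2$. Apply this to the real and imaginary parts of $\chi(z)e^{-\mathrm i\xi\cdot z}$, where $\chi\in C_c^\infty(\C)$ and $\xi\in\R^2$. For $1<r'<r$ we get
\[
\E\bigl[\|\chi\Phi^\eps_t\|^2_{H^{-r'}}\bigm|h,\eta\bigr]\le2t\|\chi\|^2\int_{\R^2}(1+|\xi|^2)^{-r'}\,\mathrm d\xi<\infty .
\]
By Rellich's theorem the fields are tight in $H^{-r}_{\mathrm{loc}}(\C)$. The first claim identifies the limit.

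For (ii), note that $U$ is stable and that $H_Uf=f$. By Lemma~\ref{L:exit}, $f_{\eps_n}\to f$ uniformly on compact subsets of $U$. If $\overline\Lambda_t\subseteq U$, then Theorem~\ref{T:2}(ii) applies, and $\psi_{t,f}=f-f(0)$.
\end{proof}

\section{Examples and related work}\label{S:examples}

We finish by applying the theorems and comparing them with the literature. Subsection~\ref{S:Z} shows that the scale $\sqrt n$ in Theorem~\ref{T:1} is the right one. Subsection~\ref{S:perc} treats lattices and percolation clusters, and Subsection~\ref{S:noshape} gives results that need no shape theorem.

\subsection{Sharpness on the integers}\label{S:Z}
For simple random walk on $\Z$ from $0$, the cluster $A_n$ is an interval. Let $r_n$ be its right end. It is classical that $r_n/n\to1/2$ (see \cite{DF91,LBG92}). We have $\sum_{x\in A_n}x/n=r_n-(n-1)/2$. So Theorem~\ref{T:2}(ii), for a test function equal to $x$ on $[-1,1]$, recovers the known limit $(r_n-n/2)/\sqrt n\Rightarrow\cN/\sqrt{12}$.

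Now take $f(x):=\one_{\{x>n/2\}}$. Then $f(A_n)/\sqrt n$ converges to the positive part of $\cN/\sqrt{12}$, which is not Gaussian. On the other hand, suppose that the probe leaves $A_{n-1}$ at distance at least $\delta\sqrt n$ from $n/2$, and that $\ell<\delta\sqrt n$. To change the value of $f$ by time $\tau_{n-1+\ell}$, it must move at least $\delta\sqrt n$ inwards before it moves $\ell$ outwards. This has probability at most $\ell/(\delta\sqrt n)$. Letting $n\to\infty$ and then $\delta\to0$, we see that $\omega_n(f,\ell)\to0$ whenever $\ell=o(\sqrt n)$. In particular, the term $\sqrt n/\ell$ in \eqref{e:main} cannot be replaced by $o(\sqrt n)/\ell$.

\subsection{Lattices and percolation clusters}\label{S:perc}
On $\Z^d$, \cite{JLS14a} proves the central limit theorem for discrete harmonic polynomials in all dimensions, and for a class of non-harmonic test functions in the plane. The sum of a harmonic function over the cluster is a martingale whose quadratic variation is again a sum over the cluster. We took this observation from there. Other test functions are handled in \cite{JLS14a} through bounds on the maximal fluctuations. The authors point out that, with the divisible sandpile as centring, this probably fails for $d>3$, and they suggest modifying the mean shape.

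The martingale method was carried over to extended sources in $\Z^2$ in \cite{Dar23}, using a polynomial rate in the shape theorem. For cylinders it was developed in \cite{JLS14b} and, over vertex-transitive bases with converging spectrum, in \cite{BSY26}. These papers have an explicit centring for their test functions, which Theorem~\ref{T:2} gives only for harmonic ones. In return, Proposition~\ref{P:mart} makes it unnecessary to replace the test function by a harmonic one. This is why we need neither a rate nor any symmetry.

\begin{cor}[Percolation clusters]
Let $d\ge2$ and $p\in(p_c(\Z^d),1]$. Let $\mathcal C$ be the infinite cluster of bond percolation, and put $\vartheta:=\P\{0\in\mathcal C\}$. For almost every $\mathcal C$ containing $0$, Theorem~\ref{T:2} applies to simple random walk on $V_n=\mathcal C/n$ with source $\delta_0$ and $a_n=n^d$. Here $X^\infty$ is Brownian motion, $\nu$ is $\vartheta$ times Lebesgue measure, and $\Lambda_t$ is the centred ball with $\nu(\Lambda_t)=t$.
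\end{cor}

\begin{proof}
(A1) follows from the ergodic theorem. By \cite{She10} and \cite[Theorem~1]{DLYY13}, for each $\delta>0$, almost surely for all large $R$, the cluster of $|\mathcal C\cap B(0,R)|$ particles lies between $\mathcal C\cap B(0,(1-\delta)R)$ and $B(0,(1+\delta)R)$. Balls are stable and the clusters increase, so (A3) holds.

For $x\in\mathcal C$, let $\alpha_n(x)$ be the Prokhorov distance between the law of the interpolated path $(X_{n^2u}-x)/n$ under $\P^x$ and the law of the limiting Brownian motion. The quenched invariance principle \cite{SS04,BB07,MP07} says that $\alpha_n(0)\to0$ almost surely on $\{0\in\mathcal C\}$. Apply the ergodic theorem to the event $\{0\in\mathcal C,\ \sup_{n\ge N}\alpha_n(0)>\delta\}$ and let $N\to\infty$. This shows that, for all $R$ and $\delta$, only $o(n^d)$ sites $x\in\mathcal C\cap B(0,Rn)$ have $\alpha_n(x)>\delta$. So (A2) holds with $V_n':=\{x/n:\alpha_n(x)\le\delta_n\}$ if $\delta_n\to0$ slowly enough.
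\end{proof}

For $p=1$ the limit is the augmented Gaussian free field of \cite{JLS14a} without its constant mode, which arises there from a Poisson number of particles. So on $\Z^d$, centring at the mean gives convergence for all bounded continuous test functions, in every dimension.

\subsection{Graphs without a shape theorem}\label{S:noshape}
For most times the modulus can be controlled by counting oscillations. Let $J_n(f,\delta)$ be the largest number of intervals $[s,s']\subseteq[0,\tau_{2n}]$, with integer ends and disjoint interiors, such that the probe satisfies $|f(X_{s'})-f(X_s)|>\delta$. Call statistics $F_n$ \emph{asymptotically normal} if the Prokhorov distance between the law of $(F_n-\E F_n)/\sqrt n$ and the centred normal law of the same variance tends to zero. That variance is allowed to degenerate.

\begin{cor}[Normality at most times]\label{C:most}
Let $\|f_n\|\le1$, and suppose that $J_n(f_n,\delta)/\sqrt n\to0$ in probability for every $\delta>0$. Then there are sets $I_n\subseteq\{1,\dots,n\}$ with $|I_n|/n\to1$ such that $f_n(A_{m_n})$ is asymptotically normal for every choice of $m_n\in I_n$. The time average $\frac1n\sum_{m\le n}f_n(A_m)$ is asymptotically normal as well.
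\end{cor}

\begin{proof}
Let $\ell\le n$. The intervals $[\tau_{m-1},\tau_{m-1+\ell}]$ with $m$ in one residue class modulo $\ell$ have disjoint interiors. So at most $\ell J_n(f_n,\delta)$ indices $m\le n$ have $O_m(f_n,\ell)>\delta$, and
\[
\bar\omega_n(\ell):=\frac1n\sum_{m\le n}\omega_m(f_n,\ell)\le\delta+2\,\E\Bigl[1\wedge\frac{\ell J_n(f_n,\delta)}{n}\Bigr].
\]
Hence $\bar\omega_n(\lceil L\sqrt n\rceil)\to0$ for every $L$. By a diagonal argument, $\bar\omega_n(\ell_n)\to0$ for some $\ell_n$ with $\ell_n/\sqrt n\to\infty$ and $\ell_n/n\to0$. Let $I_n$ be the set of $m\le n$ with $\omega_m(f_n,\ell_n)\le\bar\omega_n(\ell_n)^{1/2}$. Then $|I_n|/n\to1$ by Markov's inequality, and both claims follow from Theorem~\ref{T:1}.
\end{proof}

\begin{example}[Groups]
Consider simple random walk on a Cayley graph whose balls of radius $r$ have at least $cr^5$ vertices. This includes $\Z^d$ for $d\ge5$ and all groups of superpolynomial growth. The transition probabilities at time $s$ are at most $Cs^{-5/2}$ (see \cite{VSC92}). Hence
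\[
\E J_n(f,\delta)\le\E\tau_{2n}\le1+\sum_{s\ge1}\bigl(1\wedge2Cns^{-5/2}\bigr)=O(n^{2/5}).
\]
So Corollary~\ref{C:most} applies to \emph{every} sequence with $\|f_n\|\le1$.
\end{example}

For low-dimensional graphs there is a bound in terms of the energy $\cE(f):=\sum_{\{x,y\}}(f(x)-f(y))^2$, where the sum runs over the edges.

\begin{lemma}[Energy bound]
Let $X$ be simple random walk on an infinite, connected, locally finite graph, and let $\sigma=\delta_o$. Let $R_n$ be the supremum of the effective resistances between $o$ and $V\setminus A$ over all $A\ni o$ with $|A|\le2n$. Then $\E J_n(f,\delta)\le8R_n\cE(f)/\delta^2$.
\end{lemma}

\begin{proof}
Condition on $A=A_{2n}$. Until $\tau_A$ the probe is a random walk on the finite graph formed by the edges that touch $A$, and we work on this graph. Fix $a<b$. Each upcrossing of $[a,b]$ by $f(X)$ contains a last visit to $\{f\le a\}$, at a site $x\in A$. From there the walk reaches $\{f\ge b\}$ before it returns to $\{f\le a\}$. Let $q(x)$ be the probability of such an excursion from $x$.

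The expected number of visits to $x$ before $\tau_A$ is at most $\deg(x)R_n$. The sum of $\deg(x)q(x)$ over $\{f\le a\}$ is the effective conductance between $\{f\le a\}$ and $\{f\ge b\}$. By Dirichlet's principle, the expected number of upcrossings is therefore at most $R_n\,\cE((f\vee a)\wedge b)/(b-a)^2$. The same bound holds for downcrossings.

Apply this to the intervals $[j\delta/2,(j+1)\delta/2]$, $j\in\Z$. The energies of the truncated functions add up to at most $\cE(f)$. Every time interval counted by $J_n(f,\delta)$ contains a crossing of one of these intervals, and the claim follows.
\end{proof}

\begin{example}[Fractal graphs]
Suppose that the degrees are bounded and that $|B(o,r)|\asymp r^D$ for the graph distance, with $D<2$. Let $\|f_n\|\le1$, let $f_n$ vanish outside $B(o,Cn^{1/D})$, and let its Lipschitz constant be at most $Cn^{-1/D}$. Then $R_n=O(n^{1/D})$ and $\cE(f_n)=O(n^{1-2/D})$, so $R_n\cE(f_n)=o(\sqrt n)$. Hence Corollary~\ref{C:most} applies. This covers the Sierpi\'nski gasket graph. It also covers the planar Sierpi\'nski carpet graph, for which the existence of a limit shape is posed as a question in \cite{SH19}.
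\end{example}

\end{document}
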